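\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[lemma]{Remark}
\newtheorem{thm}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T_\Lambda}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}

\title{On the Nonlinear Stability of Cnoidal and Hexagonal KP-II Waves via Bloch Decompositions}
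\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cnoidal waves of the KP-II equation are known to be spectrally and linearly stable to transverse perturbations, while their nonlinear stability has been left open. We prove that every real nonsingular finite-gap solution of KP-II which is periodic with respect to a lattice is orbitally stable in $L^2$ of the corresponding torus, for as long as the perturbed solution exists. There is no restriction on the amplitude, the genus or the lattice. This includes the cnoidal waves and the doubly periodic hexagonal waves of genus two, for which the orbit consists of translates. For these two families we also prove linear stability to localized perturbations on the plane, uniformly in time and up to a modulation of the phase. The proofs rest on the Hessian of a conserved functional, whose Bloch operators we describe using the phase rescaling of Johnson, Zumbrun and Bronski. The sign of this Hessian comes from the maximum principle on the spectral curve.
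\end{abstract}

\section{Introduction}

This paper concerns periodic solutions of the KP-II equation, which we write as
\begin{equation}\label{kp}
4u_t=u_{xxx}+6uu_x+3h_y,\qquad h_x=u_y,
\end{equation}
with $u$ and $h$ real and $(x,y)\in\R^2$. The equation describes long waves in shallow water that depend weakly on the transverse variable $y$. Its simplest periodic solutions are the cnoidal waves of the KdV equation. It also has traveling waves that are periodic in two independent directions. These are given by theta functions of genus two, and their crests form a hexagonal pattern \cite{SF}. They agree well with wave tank experiments \cite{HSS}. Both families belong to the class of finite-gap solutions \cite{K1,DN}.

Plane waves of \eqref{kp} have long been expected to be stable. For the line soliton this was proved by Mizumachi and Tzvetkov \cite{MT} on $\R\times\mathbb T$ and by Mizumachi \cite{Mi} on $\R^2$. For cnoidal waves, one-dimensional perturbations are governed by KdV. There orbital stability is known for subharmonic perturbations \cite{DK,ND}. For localized perturbations, stability up to phase modulation was shown by Rodrigues \cite{R} for the linearized equation and recently by Bukieda and de Rijk \cite{BdR} for the full one.

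In two dimensions the results on periodic waves are linear. After the calculations of \cite{KSF} and the small-amplitude analysis of \cite{Ha}, Haragus, Li and Pelinovsky \cite{HLP} proved that all cnoidal waves are spectrally stable, and linearly stable to doubly periodic perturbations. They left the nonlinear problem open. The difficulty is that the energy of KP-II is strongly indefinite, and the higher conserved quantities that work for KdV contain increasingly singular nonlocal terms. For hexagonal waves, the periodic spectral theory of \cite{K2,FKT} integrates the flow for very regular data and provides a basis of solutions of the linearized equation, but we know of no nonlinear stability theorem.

We treat all of these waves together. Let $\{q_z\}$ be the family of finite-gap solutions attached to one spectral curve, and suppose that they are periodic with respect to a lattice $\Lambda$. Theorem \ref{main} states that $\Lambda$-periodic solutions starting near the family obey
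\[
\min_z\|u(t)-q_z\|_{L^2(\R^2/\Lambda)}\le C\min_z\|u(0)-q_z\|_{L^2(\R^2/\Lambda)}
\]
with $C$ independent of $t$. For a cnoidal wave, the perturbation may have any multiple of the wavelength as its period in $x$ and any period in $y$. Theorem \ref{linear} gives a corresponding bound for the linearized equation on $L^2(\R^2)$.

One step of our argument, Lemma \ref{bloch}, borrows a rescaling from the method of Johnson, Zumbrun and Bronski \cite{JZB} for generalized KdV equations. They avoid the Evans function by working with the Bloch operators themselves, and they treat the neutral modes as one space instead of following eigenfunctions. They then rescale the translation mode by the Bloch parameter. This replaces the phase by its gradient, as in Whitham's theory, and removes the degeneracy at zero frequency. They proposed the method with multiply periodic waves in mind. It does not apply directly to the linearization of \eqref{kp}, whose neutral eigenvalue need not be isolated. We work instead with the Hessian of a conserved functional. The Bloch operators of this Hessian are compact perturbations of the identity, and after rescaling they turn out to be uniformly positive.

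The functional combines the $L^2$ norm with one perturbation determinant of the heat operator $\partial_y-\partial_x^2-u$ for each open gap. The use of such determinants as conserved quantities follows Killip, Vi\c san and Zhang \cite{KVZ}. For $y$-independent $u$ and one gap, the functional is the Peierls--Fr\"ohlich energy, whose connection with finite-gap potentials was found by Belokolos \cite{Be}. The Green's functions and the $\bar\partial$ calculation below are in the tradition of \cite{ABF,K2,G}. The observation that gives the sign of the Hessian is that the second variation of the determinant is subharmonic on half of the spectral curve.

In Section 2 we describe the waves and construct the Green's functions. In Section 3 we define the functional, analyze its Hessian and prove the two theorems. Section 4 lists some questions that remain open.

\section{Preliminaries}

Put $\cL_u=\partial_y-\partial_x^2-u$, with formal transpose $\cL_u^t$. If $h_x=u_y$, a direct computation gives the Lax identity
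\begin{equation}\label{lax}
\Big[\partial_x^3+\tfrac32u\partial_x+\tfrac34(u_x+h),\,\cL_u\Big]=-\cX(u,h),
\qquad \cX(u,h):=\tfrac14(u_{xxx}+6uu_x+3h_y).
\end{equation}
Points of the plane are written $\ba=(x,y)$ and $\bb=(x',y')$, and $(X,Y)=\ba-\bb$. The notation $f\asymp g$ means $C^{-1}g\le f\le Cg$.

We first recall how the waves are parametrized. Let $\Gamma$ be a compact Riemann surface of genus $g\ge1$ with an antiholomorphic involution whose fixed set consists of $g+1$ ovals $O_0,\dots,O_g$. Choose $P_\infty\in O_0$ and a local parameter $1/k$ at $P_\infty$ that is real on $O_0$. The ovals divide $\Gamma$ into two halves, and $\Gamma_+$ is the one in which $\im k>0$. Normalize the holomorphic differentials by $\oint_{O_i}\omega_j=2\pi\delta_{ij}$ for $1\le i,j\le g$. Their $b$-periods form a matrix $iB$ with $B$ real and positive definite, and
\[
\vartheta(z)=\sum_{n\in\Z^g}e^{in\cdot z-n\cdot Bn/2}>0\qquad(z\in\R^g).
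\]
The Abel map defines vectors $U,V,W\in\R^g$ by
\[
A(P)=\int_{P_\infty}^P\omega=-\frac Uk-\frac V{2k^2}-\frac W{3k^3}-\cdots.
\]
Let $p$ and $E$ be the abelian integrals with zero periods along the ovals whose only singularities are $p=k-\bar q/(2k)+O(k^{-2})$ and $E=k^2+O(k^{-1})$. This defines the real number $\bar q$. Both integrals are single valued on $\Gamma_+$, and
\begin{equation}\label{Easy}
E=p^2+\bar q+O(1/p).
\end{equation}
For $z\in\R^g/2\pi\Z^g$ put $Z=Ux+Vy+z$ and
\begin{gather*}
q_z(\ba)=2\partial_x^2\log\vartheta(Z)+\bar q,\qquad
\varphi=\frac{\vartheta(Z+A(P))}{\vartheta(Z)},\qquad
\varphi^*=\frac{\vartheta(Z-A(P))}{\vartheta(Z)},\\
\psi(\ba,P)=e^{px+Ey}\varphi,\qquad \psi^*(\ba,P)=e^{-px-Ey}\varphi^*,\qquad
\zeta(P)=2(\im p,\im E).
\end{gather*}
The functions $\varphi,\varphi^*$ and their derivatives in $\ba$ are bounded uniformly in $z$ and $P\in\overline{\Gamma_+}$. They equal $1+O(1/k)$ near $P_\infty$. We often write $q$ for $q_z$. The following classical facts are all that we use from the algebro-geometric theory.

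\begin{thm}[\cite{K1,K2,DN,F}]\label{classical}
\begin{enumerate}
\item[(i)] The function $q_{z+Wt}$ solves \eqref{kp} with $h=2\partial_x\partial_y\log\vartheta$. Moreover $\cL_q\psi=0$ and $\cL_q^t\psi^*=0$.
\item[(ii)] There is a holomorphic, nowhere vanishing one-form $\Omega=(1+O(k^{-2}))\,dk$ on $\overline{\Gamma_+}\setminus\{P_\infty\}$, independent of $z$, such that
$\cK(\ba,\bb)=\psi(\ba,P)\psi^*(\bb,P)\,\Omega$ is real along the ovals and
\begin{equation}\label{fay}
\cK(\ba,\ba)=dp+\sum_{j=1}^g\partial_{z_j}\partial_x\log\vartheta(Z)\,\omega_j .
\end{equation}
\item[(iii)] For $P$ on an oval, $\psi^*(\cdot,P)$ is a constant multiple of a real function. On $O_j$ the function $\zeta$ has a constant value $\zeta^j$, where $\zeta^0=0$ and $\zeta^j=\pm(U_j,V_j)$ for $j\ge1$.
\end{enumerate}
\end{thm}

Here $-\Omega$ is the inverse square of the prime form, and \eqref{fay} is Fay's identity. By \cite{DN}, these are the real nonsingular theta-function solutions of \eqref{kp}.

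Our one assumption is periodicity. We fix a lattice $\Lambda\subset\R^2$ whose dual $\Lambda^*=\{n:n\cdot\Lambda\subset2\pi\Z\}$ contains all the vectors $(U_j,V_j)$. We write $\T=\R^2/\Lambda$ and let $\cC$ be a fundamental parallelogram. Put
\[
d(u)=\min_z\|u-q_z\|_{L^2(\T)},\qquad \cT_z=\operatorname{span}\{\partial_{z_1}q_z,\dots,\partial_{z_g}q_z\}.
\]
All constants below are uniform in $z$.

\begin{remark}\label{examples}\rm
For $g=1$ we obtain the cnoidal waves. If such a wave has $V=0$ and wavelength $L_0$, we may take $\Lambda=NL_0\Z\times L\Z$ for any integer $N\ge1$ and any $L>0$. For $g=2$ and $U,V$ linearly independent we obtain the hexagonal waves, and $\Lambda$ may be the lattice dual to that generated by $(U_1,V_1)$ and $(U_2,V_2)$, or any sublattice. In both cases the $q_z$ are the translates of one traveling wave $q$, and $\cT_z=\operatorname{span}\{q_x,q_y\}$.
\end{remark}

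Next we describe the geometry of $\Gamma_+$. Let $\eta_j$ be the harmonic measure of $O_j$, let $\mathcal G\geq0$ be the Dirichlet Green's function of $-\Delta$ on $\Gamma_+$, and let $P_R$ be the point near $P_\infty$ where $p=iR$. By Hopf's lemma the limits
\begin{equation}\label{cj}
c_j=\lim_{R\to\infty}2\pi R\,\eta_j(P_R)\quad(1\le j\le g),\qquad
\cP(P)=\lim_{R\to\infty}2\pi R\,\mathcal G(P_R,P)
\end{equation}
are positive. The function $\cP$ is the Poisson kernel at $P_\infty$. It is comparable to $\im p$ near $P_\infty$ and to the distance from the ovals elsewhere. Let $d\mu=\frac i2\Omega\wedge\overline\Omega$.

\begin{lemma}\label{geom}
The map $p$ sends $\Gamma_+$ conformally onto the upper half-plane with $g$ horizontal slits removed. The function $\re E$ is strictly decreasing up each vertical line, with a strict downward jump wherever the line crosses the interior of a slit. The map $\zeta$ is injective off a null set, and its area element satisfies $d\zeta\asymp\cP\,d\mu$.
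\end{lemma}

\begin{proof}
For real $(\alpha,\beta)\ne0$, the differential $\alpha\,dp+\beta\,dE$ has $2g$ zeros on $\Gamma$ if $\beta=0$, and $2g+1$ otherwise. The function $\re(\alpha p+\beta E)$ has a maximum and a minimum on each $O_j$ with $j\ge1$. If $\beta\neq0$, it also has an extremum on $O_0\setminus\{P_\infty\}$. These points account for all the zeros, which are therefore simple and lie on the ovals.

Since $\im p$ is constant on each oval and $p$ has a simple pole at $P_\infty$, the first assertion follows from the argument principle. The function $E'=dE/dp$ takes no real value in $\Gamma_+$, so $\im E'>0$ by \eqref{Easy}. Hence $\re E$ decreases upward and $\im E$ increases to the right. The latter gives the injectivity of $\zeta$ on the horizontal lines that miss the slits. By Hopf's lemma for $\im E'$, the function $\re E$ is strictly convex along the upper side of a slit and strictly concave along the lower side. The two sides agree at the ends, which gives the sign of the jump.

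Finally, $d\zeta=4\im(\overline{p_w}E_w)\,d^2w$ in a local coordinate $w$. If $w$ is real on an oval, then $p_wE_{ww}-p_{ww}E_w\ne0$ there, because the zeros above are simple. So the density vanishes exactly to first order on the ovals. Near $P_\infty$ we have $\im E'\asymp\im p$. This proves the last assertion.
\end{proof}

From now on we use $p=\kappa+iR$ as a coordinate on $\Gamma_+$. The ratio $\nu=\Omega/dp$ tends to $1$ at infinity and is bounded except for inverse square roots at the ends of the slits. Define
\[
N_P(\ba,\bb)=\frac1\pi\im\int_{O_0}^P\cK(\ba,\bb),\qquad
K(\ba,\bb)=\mathbf 1_{Y>0}\,\frac1\pi\im\int_{O_0}^{\kappa+i\infty}\cK(\ba,\bb),\qquad G_P=K-N_P .
\]
Since $\cK$ is real along the ovals, these do not depend on the path, and by \eqref{Easy} the kernel $K$ does not depend on $\kappa$. The kernel $N_P$ is smooth in $(\ba,\bb)$ and harmonic in $P$. It vanishes for $P\in O_0$ and is constant for $P\in O_j$. We write $N_j$ and $G_j$ for the values on $O_j$.

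We may integrate along the vertical line through $P$, bypassing any slit along its oval at no cost. If $\mathsf k(r)$ is the value of $\cK/dp$ at $p=\kappa+ir$ and $\mathsf k(-r)=\overline{\mathsf k(r)}$, this gives
\begin{equation}\label{vert}
G_P=\frac1{2\pi}\int_{|r|>R}\mathsf k(r)\,dr\quad(Y>0),\qquad
G_P=-\frac1{2\pi}\int_{|r|<R}\mathsf k(r)\,dr\quad(Y<0).
\end{equation}

\begin{lemma}\label{green}
\begin{enumerate}
\item[(i)] $G_P$ is a fundamental solution of $\cL_q$ in $\ba$ and of $\cL_q^t$ in $\bb$.
\item[(ii)] Put $g_P=e^{-pX-EY}G_P$. For $Y$ in a bounded set, uniformly in $P$,
\[
|g_P|\le C\min\big\{|Y|^{-1/2},(1+R)^{-1}|Y|^{-1}\big\},\qquad\text{and}\qquad |g_P|\le C(1+R)\ \text{ if }Y<0.
\]
For fixed $\ba,\bb$ with $Y\ne0$, we have $g_P\to0$ as $P\to P_\infty$.
\item[(iii)] For $1\le j\le g$ there are real $\kappa_j,s_j$ such that $e^{-\kappa_jX-s_jY}|G_j|\le\gamma(X,Y)$. Here $e^{\epsilon(|X|+|Y|)}\gamma\in L^2(\R^2)$ for some $\epsilon>0$, and $\gamma$ is bounded and exponentially decaying on $Y<0$.
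\item[(iv)] There is a constant $\beta$, independent of $z$, such that
\begin{equation}\label{selfcons}
q_z(\ba)=\beta+\sum_{j=1}^gc_jN_j(\ba,\ba).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The kernels $N_P$, and $K$ for $Y>0$, solve both homogeneous equations. For small $Y>0$, compute $K$ on a line with $|\kappa|\ge Y^{-1/2}$ and $|\kappa+X/(2Y)|\le Y^{-1/2}$. On that line
\[
\cK=e^{pX+p^2Y}\big(1+O(\sqrt Y)\big)\,dp,\qquad |e^{pX+p^2Y}|\le Ce^{-X^2/(4Y)}e^{-r^2Y}.
\]
Hence $K=K_0(1+O(\sqrt Y))$, where $K_0=(4\pi Y)^{-1/2}e^{-X^2/(4Y)}$ is the heat kernel. This gives (i).

(ii) On the line through $P$ we have $|e^{-pX-EY}\mathsf k(r)|\le Ce^{-(r^2-R^2)Y}|\nu|$ by \eqref{Easy}. Integration in \eqref{vert} gives the bounds. They imply $g_P\to0$ when $R\to\infty$. If $R$ stays bounded and $|\kappa|\to\infty$, then
\[
2\pi|g_P|=e^{R^2Y}\Big|\int e^{ir(X+2\kappa Y)-r^2Y}\,dr\Big|+o(1),
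\]
with the range of integration in \eqref{vert}. This tends to zero after an integration by parts.

(iii) Let $\kappa_j$ be the abscissa of an interior point of the $j$th slit. Let $s^+(\kappa)<s^-(\kappa)$ be the values of $\re E$ on its upper and lower sides, and choose $s_j$ strictly between $s^+(\kappa_j)$ and $s^-(\kappa_j)$. For $\kappa$ near $\kappa_j$ and fixed $Y_0>0$, formula \eqref{vert} and Lemma \ref{geom} give
\[
|G_j|\le Ce^{\kappa X+s^+(\kappa)Y}\quad(Y\ge Y_0),\qquad |N_j|\le Ce^{\kappa X+s^-(\kappa)Y}\quad(Y\le Y_0).
\]
Take $\kappa=\kappa_j-\epsilon'\operatorname{sign}X$ with $\epsilon'$ small. For $0<Y<Y_0$ also use $|K|\le CK_0$. Since $\int K_0^2\,dX=CY^{-1/2}$ is integrable near $Y=0$, the claim follows.

(iv) By \eqref{fay}, the function $N_P(\ba,\ba)-\pi^{-1}\im p$ equals $\pi^{-1}\sum_i\partial_{z_i}\partial_x\log\vartheta\,\im A_i(P)$. It is bounded and harmonic and vanishes on $O_0$, so it also equals $\sum_j(N_j(\ba,\ba)-\zeta^j_1/(2\pi))\eta_j(P)$. Evaluate both expressions at $P_R$, multiply by $2\pi R$ and let $R\to\infty$. Since $R\im A(P_R)\to U$, the first tends to $q-\bar q$, and \eqref{cj} gives \eqref{selfcons}.
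\end{proof}

\section{Bloch Decompositions and Stability}

We now construct the conserved functional and study its Hessian one Bloch parameter at a time. Let $\mathfrak B$ be the Voronoi cell of $\Lambda^*$ at the origin. The Bloch transform
\[
\check v(\xi)(\ba)=\sum_{\lambda\in\Lambda}e^{-i\xi\cdot(\ba+\lambda)}v(\ba+\lambda),\qquad\xi\in\mathfrak B,
\]
is a multiple of a unitary map from $L^2(\R^2)$ onto $L^2(\mathfrak B;L^2(\T))$. It turns an operator $F$ that commutes with $\Lambda$-translations into a family of operators $F_\xi$ on $L^2(\T)$. We let $\Tr F$ be the average of $\operatorname{tr}F_\xi$ over $\mathfrak B$. For the products that occur below, this is the integral over $\cC$ of the kernel of $F$ on the diagonal.

The central object is the real symmetric operator
\begin{equation}\label{H}
(\cH v)(\ba)=v(\ba)+\sum_{j=1}^gc_j\int_{\R^2}G_j(\ba,\bb)G_j(\bb,\ba)v(\bb)\,d\bb .
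\end{equation}
It depends on $z$ but not on the choice of $\Lambda$. We write $\cH[v]=\langle\cH v,v\rangle$. By Lemma \ref{green}(iii), $\cH$ is bounded on $L^2(\R^2)$, and $\cH_\xi-I$ is a Hilbert--Schmidt operator that depends analytically on $\xi$. The operator $\cH_0$ is \eqref{H} acting on periodic functions.

\begin{lemma}\label{functional}
There are $\delta_1>0$ and a real-analytic functional $\cE$ on $\{u\in L^2(\T):d(u)<\delta_1\}$ such that
\begin{equation}\label{taylor}
\cE(q_z+v)=\tfrac12\cH_0[v]+O(\|v\|^3)\qquad\text{for }\|v\|<\delta_1 .
\end{equation}
We have $\cH_0\cT_z=0$. If $u,h$ are smooth and periodic, $h_x=u_y$ and $d(u)<\delta_1$, then the gradient $\cR(u)$ of $\cE$ is orthogonal to $\cX(u,h)$, $u_x$ and $u_y$.
\end{lemma}

\begin{proof}
Let $\mathsf G_j$ be the operator with kernel $e^{-\kappa_jX-s_jY}G_j$. It is bounded on $L^2(\R^2)$ and is the two-sided inverse of $\cL_q$ conjugated by $e^{\kappa_jx+s_jy}$. The weight cancels in traces and on the diagonal. The periodization of $\gamma$ belongs to $L^2(\T)$, so $\|\mathsf G_{j,\xi}v\|_{HS}\le C\|v\|_{L^2(\T)}$, where $v$ acts by multiplication. Hence there is $\delta_0>0$ such that
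\begin{equation}\label{Ez}
\cE_z(u)=\frac12\|v\|^2+\sum_{j=1}^gc_j\sum_{n\ge2}\frac1n\Tr(\mathsf G_jv)^n,\qquad v=u-q_z,
\end{equation}
is analytic for $\|v\|<\delta_0$ and has the expansion \eqref{taylor}.

We compute its gradient at a smooth $u$. The operator $\mathsf G_j[u]=(I-\mathsf G_jv)^{-1}\mathsf G_j$ is the two-sided inverse of the conjugated $\cL_u$, so it does not depend on $z$. The difference
\[
\mathsf G_j[u]-\mathsf G_j=\mathsf G_j\big(v+v\,\mathsf G_j[u]\,v\big)\mathsf G_j
\]
has a continuous kernel, because the rows and columns of $\mathsf G_j$ vary continuously in $L^2(\R^2)$. By \eqref{Ez}, the gradient of $\cE_z$ is $v$ plus the sum of $c_j$ times the diagonal of this kernel.

Remove the weight from the kernel of $\mathsf G_j[u]$ and write the result as $K_u-N_j[u]$, where $K_u$ is the fundamental solution of $\cL_u$ supported in $Y\ge0$. Then $N_j[u]$ is annihilated by $\cL_u$ in $\ba$ and by $\cL_u^t$ in $\bb$. It is therefore annihilated by $(\cL_u^t\cL_u)_{\ba}+(\cL_u\cL_u^t)_{\bb}$. This operator is hypoelliptic, since its anisotropic principal part is $-\partial_y^2+\partial_x^4-\partial_{y'}^2+\partial_{x'}^4$. So $N_j[u]$ is smooth. Approaching the diagonal from $Y<0$ and using \eqref{selfcons}, we find that the gradient is
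\begin{equation}\label{grad}
\cR(u)(\ba)=u(\ba)-\beta-\sum_{j=1}^gc_jN_j[u](\ba,\ba).
\end{equation}
This does not depend on $z$, and by \eqref{selfcons} it vanishes at every $q_{z'}$. Differentiating in $z'$ gives $\cH_0\cT_z=0$.

By density of smooth functions, two of the functionals differ by a constant on their common domain. When $\|q_z-q_{z'}\|<\delta_0$, this means
\begin{equation}\label{cocycle}
\cE_z(u)-\cE_{z'}(u)=\cE_z(q_{z'}).
\end{equation}
The right side vanishes when $|z-z'|$ is small, as we see by integrating $\cR=0$ along a segment in $z'$. It also vanishes whenever $\|q_z-q_{z'}\|$ is small. Otherwise there would be $z_n\to z$ and $z_n'\to z'$ with $q_z=q_{z'}$ and $\cE_{z_n}(q_{z_n'})\ne0$. But then $\cE_z=\cE_{z'}$, and \eqref{cocycle} gives $\cE_{z_n}(q_{z_n'})=\cE_{z_n}(q_z)+\cE_{z'}(q_{z'_n})=0$ for large $n$. Thus the $\cE_z$ define one functional $\cE$ on $\{d<\delta_1\}$ if $\delta_1$ is small.

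It remains to prove the orthogonality. Integration by parts shows that $u-\beta$ is orthogonal to $\cX$, $u_x$ and $u_y$; note that $\int uh_y=-\int h_xh=0$. Each of these three functions has the form $-[D,\cL_u]$ for a differential operator $D$ with periodic coefficients. We take for $D$ the operator in \eqref{lax}, $\partial_x$ and $\partial_y$, respectively. The kernel $N=N_j[u]$ is smooth and invariant under simultaneous $\Lambda$-translations of $\ba$ and $\bb$. Hence
\[
-\int_\cC\big([D,\cL_u]_{\ba}N\big)(\ba,\ba)\,d\ba
=\int_\cC\big((\cL_u)_{\ba}D_{\ba}N\big)(\ba,\ba)\,d\ba
=\int_\cC\big(D_{\ba}(\cL_u^t)_{\bb}N\big)(\ba,\ba)\,d\ba=0 .
\]
With \eqref{grad}, this completes the proof.
\end{proof}

The problem is now to find the sign of $\cH$. It is easier to do this on the whole plane than on the torus. Introduce the products and the transform
\[
\Phi_P=\psi(\cdot,P)\,\overline{\psi^*(\cdot,P)}=e^{i\zeta(P)\cdot\ba}\,\varphi\,\overline{\varphi^*},
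\qquad \tilde v(P)=\int_{\R^2}v\,\overline{\Phi_P}\,d\ba .
\]
Each $\Phi_P$ is a bounded Bloch wave. For the zero background, $\tilde v$ would be the Fourier transform.

\begin{lemma}\label{positive}
For real $v\in C_c^\infty(\R^2)$,
\[
\cH[v]\ge\frac2{\pi^2}\int_{\Gamma_+}|\tilde v|^2\,\cP\,d\mu .
\]
\end{lemma}

\begin{proof}
Consider the function
\[
T(P)=\iint G_P(\ba,\bb)G_P(\bb,\ba)v(\ba)v(\bb)\,d\ba\,d\bb .
\]
It is smooth on $\overline{\Gamma_+}\setminus\{P_\infty\}$. It vanishes on $O_0$, because $K(\ba,\bb)K(\bb,\ba)=0$. It has a constant value $T_j$ on $O_j$, and $\cH[v]=\|v\|^2+\sum c_jT_j$. It is also bounded, since Lemma \ref{green}(ii) gives, with $\rho=1+R$,
\[
|T(P)|\le C\int_0^{\rho^{-2}}\rho\,Y^{-1/2}\,dY+C\int_{\rho^{-2}}^\infty\rho^{-2}Y^{-2}\,dY\le C .
\]
Both factors in the integrand of $T$ are harmonic in $P$. For holomorphic $f_1,f_2$ we have $\Delta(\im f_1\im f_2)=2\re(f_1'\overline{f_2'})$. Moreover
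\[
\psi(\ba)\psi^*(\bb)\,\overline{\psi(\bb)\psi^*(\ba)}=\Phi_P(\ba)\overline{\Phi_P(\bb)} .
\]
Therefore
\begin{equation}\label{subh}
\Delta T\,d\kappa\,dR=\frac2{\pi^2}|\tilde v|^2\,d\mu\ge0 .
\end{equation}

We claim that
\begin{equation}\label{limit}
\lim_{R\to\infty}2\pi R\,T(P_R)=-\|v\|^2 .
\end{equation}
Use \eqref{vert} on the line $\kappa=0$, labeling quantities by $r$ and extending them to $r<0$ by conjugation. By symmetry in $\ba$ and $\bb$,
\[
T(P_R)=-\frac1{2\pi^2}\iint_{|r|>R>|r'|}\nu_r\nu_{r'}\iint_{y>y'}e^{(E_r-E_{r'})(y-y')}m_+(y)m_-(y')\,dy\,dy'\,dr\,dr',
\]
where
\[
m_+=\int v\,e^{i(r-r')x}\varphi_r\varphi^*_{r'}\,dx,\qquad m_-=\int v\,e^{-i(r-r')x}\varphi^*_r\varphi_{r'}\,dx .
\]
The functions $m_\pm$ have support in a fixed interval and decay faster than any power of $|r-r'|$. So the inner integral is $O\big((1+|r-r'|)^{-n}(r^2-r'^2)^{-1}\big)$ for every $n$. It follows that the region where $|r'|<R/2$ or $rr'<0$ contributes $o(1/R)$.

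In the rest put $r=\pm(R+\sigma)$ and $r'=\pm(R-\sigma')$, with $\sigma,\sigma'>0$, and let $\tau=\sigma+\sigma'$. Then $R$ times the integrand is dominated by $C\tau^{-1}(1+\tau)^{-n}$, which is integrable on the quadrant. By \eqref{Easy} it converges to
\[
\frac1{2\tau}\int\Big|\int v\,e^{i\tau x}dx\Big|^2dy .
\]
By Plancherel's theorem each choice of sign contributes $\pi\|v\|^2/2$ to the limit of $R$ times the integral. This proves \eqref{limit}.

Now let $\chi\in C_c^\infty(\Gamma_+)$ with $0\le\chi\le1$. By \eqref{subh}, the function
\[
T(P)-\sum_jT_j\eta_j(P)+\frac2{\pi^2}\int\mathcal G(P,\cdot)\,\chi\,|\tilde v|^2\,d\mu
\]
is subharmonic. It is bounded and vanishes on the boundary, except possibly at the one point $P_\infty$. It is therefore nonpositive. Evaluate it at $P_R$, multiply by $2\pi R$ and use \eqref{cj} and \eqref{limit}. This gives
\[
\frac2{\pi^2}\int\chi\,|\tilde v|^2\,\cP\,d\mu\le\|v\|^2+\sum_jc_jT_j=\cH[v].
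\]
Let $\chi$ increase to $1$.
\end{proof}

Thus $\cH\ge0$. To see how much it controls, we recover $v$ from $\tilde v$.

\begin{lemma}\label{inversion}
For real $v\in C_c^\infty(\R^2)$, the functions
\[
v_\varrho=\frac2{\pi^2}\im\int_{|p|<\varrho}\tilde v(P)\,\partial_x\Phi_P\,d\mu
\]
converge to $v$ in the sense of distributions as $\varrho\to\infty$.
\end{lemma}

\begin{proof}
For real $\phi\in C_c^\infty(\R^2)$ define the $(1,0)$-form
\[
\Xi=\iint\phi_x(\ba)\,G_P(\ba,\bb)\,v(\bb)\,\cK(\bb,\ba)\,d\ba\,d\bb .
\]
It is real along the ovals. Since $\bar\partial G_P=(2\pi i)^{-1}\overline{\cK(\ba,\bb)}$, we have $d\Xi=\pi^{-1}\,\widetilde{\phi_x}\;\overline{\tilde v}\,d\mu$.

To find the behavior of $\Xi$ at infinity, put $m_P(\ba)=\int g_P(\ba,\bb)v(\bb)\varphi(\bb,P)\,d\bb$. Then $\Xi=\big(\int\phi_x\varphi^*m_P\big)\Omega$. By Lemma \ref{green}(ii) and dominated convergence, $m_P\to0$ in $L^1_{\rm loc}$ as $P\to P_\infty$. By Lemma \ref{green}(i),
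\[
-2p\,\partial_xm_P=v\varphi-\big(\partial_y-\partial_x^2-q+E-p^2\big)m_P .
\]
The right side tends to $v$ in distributions, because $E-p^2$ is bounded. As $\varphi^*=1+O(1/p)$, we obtain
\[
\Xi=\big(\langle\phi,v\rangle+o(1)\big)\frac{dp}{2p}\qquad(P\to P_\infty).
\]
Apply Stokes' theorem on $\{|p|<\varrho\}$ and take imaginary parts. The ovals contribute nothing, and the semicircle contributes $\frac\pi2\langle\phi,v\rangle+o(1)$. Hence
\[
\langle\phi,v\rangle=\lim_{\varrho\to\infty}\frac2{\pi^2}\im\int_{|p|<\varrho}\widetilde{\phi_x}\;\overline{\tilde v}\,d\mu=\lim_{\varrho\to\infty}\langle\phi,v_\varrho\rangle .\qedhere
\]
\end{proof}

The weight $\cP$ in Lemma \ref{positive} vanishes on the ovals, so $\cH$ cannot control all of $v$. The next lemma shows that only a phase is lost, and that its gradient is controlled.

\begin{lemma}\label{phase}
We can write $v_\varrho=\theta_\varrho\cdot\partial_zq+w_\varrho$, where $\theta_\varrho:\R^2\to\R^g$ is smooth and
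\[
\|\nabla\theta_\varrho\|^2_{L^2(\R^2)}+\|w_\varrho\|^2_{L^2(\R^2)}\le C\,\cH[v],
\]
with $C$ independent of $\varrho$ and $v$.
\end{lemma}

\begin{proof}
For $P$ on an oval, Theorem \ref{classical}(iii) shows that $\Phi_P=c\,\psi\psi^*$ with $|c|=1$. So \eqref{fay} gives
\begin{equation}\label{onoval}
\partial_x\Phi_P=\frac c2\sum_{i=1}^g\frac{\omega_i}{\Omega}\,\partial_{z_i}q .
\end{equation}
Partition $\Gamma_+$ into sets $\mathcal U_0,\dots,\mathcal U_g$, where $\mathcal U_j$ contains a collar of $O_j$. We claim that on $\mathcal U_j$
\begin{equation}\label{split}
\partial_x\Phi_P=e^{i(\zeta-\zeta^j)\cdot\ba}\big(\alpha(P)\cdot\partial_zq+\cP(P)F_P\big),\qquad
|\zeta-\zeta^j|\,|\alpha|\le C\cP,\qquad\|F_P\|_{C^3(\T)}\le C .
\end{equation}

Since $\zeta^j\in\Lambda^*$, the function $e^{-i(\zeta-\zeta^j)\cdot\ba}\partial_x\Phi_P$ is periodic. Away from the ovals and from $P_\infty$ we take $\alpha=0$. Near an oval, but away from $P_\infty$, this periodic function depends smoothly on $P$. It therefore differs by $O(\cP)$ from its value \eqref{onoval} at the nearest point of the oval. Also $|\zeta-\zeta^j|=O(\cP)$ there, so \eqref{split} holds.

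Near $P_\infty$ the periodic function is $2iR\,\varphi\overline{\varphi^*}+\partial_x(\varphi\overline{\varphi^*})$, and its first term is $O(\cP)$. The second term is a smooth function of $1/k$. It differs by $O(|\im(1/k)|)=O(\cP)$ from its value at the point of $O_0$ with coordinate $\re(1/k)$. By \eqref{onoval}, that value is $\alpha\cdot\partial_zq$ with $\alpha=O(|p|^{-2})$. Since $|\zeta|\le C|p|\cP$, the claim \eqref{split} follows.

Now write $\tilde v\,\cP\,d\mu=f\,d\zeta$. By Lemmas \ref{geom} and \ref{positive}, we may regard $f$ as a function of $\zeta$ with $\int|f|^2d\zeta\le C\cH[v]$. Inserting \eqref{split} in $v_\varrho$ gives the decomposition, with $\theta_\varrho$ and $w_\varrho$ equal to $2/\pi^2$ times the imaginary parts of
\[
\sum_j\int_{\mathcal U_j\cap\{|p|<\varrho\}}e^{i(\zeta-\zeta^j)\cdot\ba}\,\frac{\alpha}{\cP}\,f\,d\zeta
\qquad\text{and}\qquad
\sum_j\int_{\mathcal U_j\cap\{|p|<\varrho\}}e^{i(\zeta-\zeta^j)\cdot\ba}F_P(\ba)\,f\,d\zeta .
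\]
Both integrals converge absolutely, because $f\,d\zeta/\cP=\tilde v\,d\mu$. Plancherel's theorem and \eqref{split} bound $\nabla\theta_\varrho$. For $w_\varrho$, expand $F_P$ in a Fourier series on $\T$. Its coefficients are $O((1+|n|)^{-3})$ uniformly in $P$, so we may apply Plancherel's theorem to each term and sum.
\end{proof}

We can now describe the Bloch operators of $\cH$. Let $\Pi$ be the orthogonal projection of $L^2(\T)$ onto the whole neutral space $\cT_z$. As in \cite{JZB}, we rescale this space by the Bloch parameter and leave its complement unchanged:
\[
S(\xi)=|\xi|^{-1}\Pi+(I-\Pi).
\]

\begin{lemma}\label{bloch}
For $0\ne\xi\in\mathfrak B$ we have $C^{-1}I\le S(\xi)\cH_\xi S(\xi)\le CI$. More precisely, for all $\xi\in\mathfrak B$ and $w\in L^2(\T)$,
\begin{equation}\label{equiv}
\cH_\xi[w]\asymp|\xi|^2\|\Pi w\|^2+\|(I-\Pi)w\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
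Let $\lambda_1,\lambda_2$ generate $\Lambda$. The functions $\partial_zq$ are periodic and bounded. So Lemma \ref{phase}, together with Poincar\'e's inequality on each cell, gives
\[
\sum_{i=1}^2\|v_\varrho(\cdot+\lambda_i)-v_\varrho\|^2_{L^2(\R^2)}
+\sum_{\lambda\in\Lambda}\dist^2_{L^2(\cC+\lambda)}(v_\varrho,\cT_z)\le C\,\cH[v].
\]
Each term on the left is lower semicontinuous under convergence of distributions. For the distances, this is because the test functions in a cell that are orthogonal to $\cT_z$ are dense in the orthogonal complement of $\cT_z$. By Lemma \ref{inversion}, the inequality holds with $v$ in place of $v_\varrho$. It extends to all complex $v\in L^2(\R^2)$ by density.

Both sides are bounded quadratic forms that are invariant under $\Lambda$. The Bloch transform therefore gives
\[
\sum_{i=1}^2|e^{i\xi\cdot\lambda_i}-1|^2\|w\|^2+\dist^2_{L^2(\cC)}(e^{i\xi\cdot\ba}w,\cT_z)\le C\,\cH_\xi[w]
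\]
for almost every $\xi$, and then for every $\xi$ by continuity. The first sum is comparable to $|\xi|^2\|w\|^2$ on $\mathfrak B$. The distance differs from $\|(I-\Pi)w\|$ by at most $C|\xi|\|w\|$. This proves the lower bound in \eqref{equiv}.

For the upper bound, note that $\xi\mapsto\cH_\xi[\Pi w]$ is smooth and nonnegative. It vanishes at $\xi=0$ by Lemma \ref{functional}, so it is at most $C|\xi|^2\|\Pi w\|^2$. Since $\cH_\xi\ge0$, we also have $\cH_\xi[w]\le2\cH_\xi[\Pi w]+2\cH_\xi[(I-\Pi)w]$, and the bound follows.
\end{proof}

In particular, the kernel of $\cH_0$ is exactly $\cT_z$, and the eigenvalues that bifurcate from it are of exact order $|\xi|^2$. The first fact gives our main result.

\begin{thm}\label{main}
Let $\{q_z\}$ be a family of real nonsingular finite-gap solutions of \eqref{kp} as in Section 2, of any genus $g\ge1$, and let $\Lambda$ be any lattice with $(U_j,V_j)\in\Lambda^*$ for all $j$. There are $\delta,C>0$ with the following property. If $(u,h)$ is a smooth $\Lambda$-periodic solution of \eqref{kp} on a time interval $I\ni0$, and $d(u(0))<\delta$, then
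\[
d(u(t))\le C\,d(u(0))\qquad\text{for all }t\in I .
\]
In particular, every cnoidal wave and every hexagonal wave is orbitally stable in $L^2(\T)$, modulo translations, for each lattice $\Lambda$ of its periods.
\end{thm}

\begin{proof}
Suppose that $d(u)<\delta_1$, and let $z$ minimize $\|u-q_z\|$. Then $v=u-q_z$ is orthogonal to $\cT_z$. By \eqref{equiv} at $\xi=0$ and by \eqref{taylor}, there is $\delta_2\in(0,\delta_1)$ such that
\[
C_1^{-1}d(u)^2\le\cE(u)\le C_1d(u)^2\qquad\text{whenever }d(u)\le\delta_2 .
\]
Along a solution, Lemma \ref{functional} gives $\frac d{dt}\cE(u)=\langle\cR(u),\cX(u,h)\rangle=0$ as long as $d(u)\le\delta_2$. During that time $d(u(t))\le C_1d(u(0))$. We may assume $C_1\geq1$ and take $\delta=\delta_2/(2C_1)$. Then the continuous function $d(u(t))$ never reaches $\delta_2$. The last assertion follows from Remark \ref{examples}.
\end{proof}

\begin{remark}\label{cauchy}\rm
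Bourgain \cite{Bo} proved that on the square torus, smooth data whose mean in $x$ is independent of $y$ give global smooth solutions of KP-II, and that the flow extends continuously to such data in $L^2$. Scaling and passage to a covering torus carry this statement to a dense set of rectangular tori. On any torus where it holds, Theorem \ref{main} applies with $I=\R$ and extends by approximation to $L^2$ data. For other lattices, the theorem is an estimate on the interval of existence.
\end{remark}

We turn to localized perturbations, for which all Bloch parameters are needed at once. Let $q$ be a cnoidal or hexagonal wave with velocity $\bc\in\R^2$, so that $\cX(q,h)+\bc\cdot\nabla q=0$. In the moving frame, the linearization of \eqref{kp} is
\begin{equation}\label{lin}
v_t=\cB v:=\tfrac14\big(v_{xxx}+6(qv)_x+3\partial_x^{-1}v_{yy}\big)+\bc\cdot\nabla v .
\end{equation}
A solution is a real function $v\in C(\R;L^2(\R^2))$ that satisfies the $x$-derivative of \eqref{lin} in distributions. The usual energy estimate gives a unique solution for each datum in $L^2(\R^2)$. Following the notion of space-modulated stability in \cite{JNRZ,R}, we measure it by
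\[
\|v\|_{\rm mod}=\inf_{\theta\in H^1(\R^2;\R^2)}\Big(\|\nabla\theta\|_{L^2}+\|v-\theta\cdot\nabla q\|_{L^2}\Big)\le\|v\|_{L^2}.
\]

\begin{thm}\label{linear}
For every cnoidal or hexagonal wave $q$ there is a constant $C$ such that all solutions of \eqref{lin} satisfy
\[
\|v(t)\|_{\rm mod}\le C\|v(0)\|_{\rm mod}\qquad(t\in\R).
\]
\end{thm}

\begin{proof}
We first show that $\cH[v]\asymp\|v\|_{\rm mod}^2$. If $\hat\theta$ is supported in $\mathfrak B$, the Bloch transform of $\theta\cdot\nabla q$ is a constant times $\hat\theta(\xi)\cdot\nabla q$. Given $v$, choose such a $\theta$ for which this equals $\Pi\check v(\xi)$, with $|\hat\theta(\xi)|\le C\|\Pi\check v(\xi)\|$. Then \eqref{equiv} gives $\|v\|_{\rm mod}^2\le C\cH[v]$. Conversely, split any $\theta\in H^1$ into a part with spectrum in $\mathfrak B$ and a remainder. The remainder has $L^2$ norm at most $C\|\nabla\theta\|$. So \eqref{equiv} gives $\cH[\theta\cdot\nabla q]\le C\|\nabla\theta\|^2$, and hence $\cH[v]\le C\|v\|^2_{\rm mod}$.

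It remains to show that $\cH[v(t)]$ is constant. Let $w$ be a trigonometric polynomial on $\T$ such that no frequency of $e^{i\xi\cdot\ba}w$ has vanishing first component. Suppose first that $\xi$ is rational with respect to $\Lambda^*$ and that $2\xi\notin\Lambda^*$. Then $v=\re(e^{i\xi\cdot\ba}w)$ is periodic for a sublattice of $\Lambda$. Apply Lemma \ref{functional} for that sublattice to $u=q+\epsilon v$, with $h$ replaced by $h+\epsilon\partial_x^{-1}v_y$. It gives
\[
0=\langle\cR(u),\cX+\bc\cdot\nabla u\rangle=\epsilon^2\langle\cH v,\cB v\rangle+O(\epsilon^3).
\]
Thus $\re\langle\cH_\xi w,\cB_\xi w\rangle=0$, and by continuity this holds without the two restrictions on $\xi$. Integrating in $\xi$, we obtain $\langle\cH v,\cB v\rangle=0$ for every real $v\in L^2(\R^2)$ whose Fourier transform has compact support disjoint from the axis $\{\xi_1=0\}$.

For a solution $v$, let $J=\chi(D/n)\big(1-\chi_1(D_x/\epsilon)\big)$, where $\chi$ and $\chi_1$ are even smooth cutoffs equal to $1$ near the origin. Then $Jv$ belongs to the class just described, and
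\[
(Jv)_t=\cB Jv+\tfrac32\,\partial_x[J,q]v,\qquad\text{so}\qquad
\frac d{dt}\cH[Jv]=3\,\langle\cH Jv,\partial_x[J,q]v\rangle .
\]
Integrate in time, let $\epsilon\to0$, and then let $n\to\infty$. By Friedrichs' lemma, $\partial_x[\chi(D/n),q]v$ tends to zero in $L^2$ and is bounded by $C\|v\|$. Hence $\cH[v(t)]=\cH[v(0)]$.
\end{proof}

\section{Conclusions}

We have shown that the periodic finite-gap solutions of KP-II are local minimizers of a conserved functional on $L^2$, nondegenerate in the directions transverse to their own family. This gives the nonlinear transverse stability of all cnoidal waves, and the same argument covers the hexagonal waves. Lemma \ref{bloch}, stated with the rescaling of \cite{JZB}, shows that the Hessian degenerates at long wavelengths only by replacing the phase with its gradient. This gives linear stability on the plane, without requiring the neutral eigenvalue of the linearized equation to be isolated.

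Some questions remain. The constants in Theorem \ref{main} depend on the lattice, and we have not proved nonlinear stability to perturbations in $L^2(\R^2)$. Lemma \ref{bloch} supplies the quadratic estimate that such a theorem would need. What is missing is a bound for the remainder in \eqref{taylor} in terms of the phase gradient, together with a global theory of the Cauchy problem on a periodic background. Such a result would be the two-dimensional counterpart of \cite{BdR}. It would also be natural to treat backgrounds that are only quasi-periodic, since Lemmas \ref{positive} and \ref{inversion} make no use of the lattice.

\end{document}
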